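\documentclass[a4paper,12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{Nonlinear homogenisation for $P(\phi)_2$:\\ universality for anharmonic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
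\maketitle

\begin{abstract}
We study two dimensional lattice fields with an arbitrary uniformly convex gradient interaction and a weak polynomial self-interaction. After renormalisation, their Langevin dynamics and Gibbs measures converge to the dynamical and Euclidean $P(\phi)_2$ models with homogenised stiffness. The anharmonicity is not assumed to be small.
\end{abstract}

\tableofcontents

\section{Introduction}

This article identifies the $\eps\to0$ limit of the lattice equation
\begin{equation}\label{eq:main}
\partial_t\phi_\eps=\dv\big(\eps^{-1}V'(\eps\nabla\phi_\eps)\big)-\phi_\eps-P_\eps'(\phi_\eps)+\sqrt2\,\xi_\eps
\end{equation}
on the torus $\T^2=\R^2/\Z^2$ with mesh $\eps=1/N$. Here $\nabla$ and $\dv$ are finite differences, $V'(y)=(V_1'(y_1),V_2'(y_2))$, and $\xi_\eps$ is the average over lattice cells of a space-time white noise $\xi$. The polynomial $P_\eps$ is a renormalisation, described below, of a fixed polynomial $P$. Our standing hypothesis is as follows.

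\begin{assumption}\label{as:V}
The potentials $V_1,V_2\in\cC^2(\R)$ satisfy $0<c_-\le V_i''\le c_+<\infty$. The polynomial $P(y)=\sum_{k=0}^{2n}c_ky^k$ has $n\ge2$ and $c_{2n}>0$.
\end{assumption}

Equation \eqref{eq:main} is the diffusively rescaled Langevin dynamics of the Gibbs measure $\mu_\eps\propto\exp(-\int_{\T^2}P_\eps(\phi))\,\nu_\eps$, where
\begin{equation}\label{eq:nu}
\nu_\eps({\rm d}\phi)\propto\exp\Big(-\sum_{x}\sum_{i=1}^2V_i\big(\phi(x+\eps e_i)-\phi(x)\big)-\frac{\eps^2}2\sum_x\phi(x)^2\Big)\prod_x{\rm d}\phi(x)
\end{equation}
is the anharmonic crystal \cite{BLL}, also called the Ginzburg--Landau $\nabla\phi$ model, with a small mass. Its homogenised operator is $\lL_0=\dv(\widehat a\nabla)$. The constant matrix $c_-\le\widehat a\le c_+$ depends only on $V$, and is given by the corrector formula \eqref{eq:ahat}.

Two singular limits are present in \eqref{eq:main}, and each is understood in the absence of the other. If $P=0$, the fluctuations become Gaussian at large scales by homogenisation \cite{NS,GOS}. If $V$ is quadratic, \eqref{eq:main} is the usual lattice approximation of $P(\phi)_2$, which converges after Wick renormalisation. The question is whether $P(\phi)_2$ still appears when both are present. The increments $\eps\nabla\phi_\eps$ are of order one, so the nonlinearity of $V'$ does not fade as $\eps\to0$. There is no Gaussian field at the lattice scale to expand around, and no Wiener chaos of finite order in which to estimate products.

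We follow the idea that Chen and Xu \cite{CX} used for linear operators with periodic coefficients: renormalise with respect to the stationary solution of the \emph{unhomogenised} equation, bound the remainder using ellipticity alone, and homogenise last. Let $\psi_\eps$ and $\psi_0$ be the stationary solutions to
\begin{equation}\label{eq:psi}
\partial_t\psi_\eps=\dv\big(\eps^{-1}V'(\eps\nabla\psi_\eps)\big)-\psi_\eps+\sqrt2\,\xi_\eps\;,\qquad
\partial_t\psi_0=(\lL_0-1)\psi_0+\sqrt2\,\xi\;.
\end{equation}
For a random variable $X$ with all moments, its Appell polynomials are defined by
\begin{equation}\label{eq:appell}
A_0=1\;,\qquad A_k'=kA_{k-1}\;,\qquad \E A_k(X)=0\quad(k\ge1)\;.
\end{equation}
Their coefficients are polynomials in the moments of $X$, and they are the Hermite polynomials if $X$ is a centred Gaussian. Let $A_{k,\eps}$ be those of $X=\psi_\eps(0,0)$, and set
\[
P_\eps=\sum_{k=0}^{2n}c_kA_{k,\eps}\;,\qquad \psi_\eps^{\diamond k}=A_{k,\eps}(\psi_\eps)\;.
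\]
We write $\psi_0^{\diamond k}$ for the usual Wick powers of the Gaussian field $\psi_0$. Taylor's formula gives
\begin{equation}\label{eq:binomial}
P_\eps(\psi_\eps+u)=\sum_{j=0}^{2n}\frac1{j!}\psi_\eps^{\diamond j}P^{(j)}(u)\;.
\end{equation}
Hence the remainder $u_\eps=\phi_\eps-\psi_\eps$ solves
\begin{equation}\label{eq:u}
\partial_tu_\eps=\dv\big(a_\eps[u_\eps]\nabla u_\eps\big)-u_\eps-\sum_{j=0}^{2n-1}\frac1{j!}\psi_\eps^{\diamond j}P^{(j+1)}(u_\eps)\;,
\end{equation}
where $a_\eps[u]$ is the diagonal matrix
\[
a_\eps[u]=\int_0^1V''\big(\eps\nabla\psi_\eps+\theta\eps\nabla u\big)\dd\theta\;.
\]
This coefficient oscillates in space and time, is correlated with the noise, and depends on the solution. It does, however, always lie between $c_-$ and $c_+$. The expected limit of \eqref{eq:u} is
\begin{equation}\label{eq:u0}
\partial_tu_0=(\lL_0-1)u_0-\sum_{j=0}^{2n-1}\frac1{j!}\psi_0^{\diamond j}P^{(j+1)}(u_0)\;,\qquad u_0(0)=\phi_0(0)-\psi_0(0)\;.
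\end{equation}
The process $\phi_0=\psi_0+u_0$ is by definition the dynamical $P(\phi)_2$ model \cite{DPD,MW,TW}. We can now state the result.

\begin{thm}\label{th:main}
Suppose that Assumption~\ref{as:V} holds.
\begin{enumerate}
\item[(i)] Assume that $\phi_\eps(0)\to\phi_0(0)$ in probability in $\cC^{-\kappa}$ for all $\kappa\in(0,1)$. Then, for all $0<\tau<T$ and $\kappa\in(0,1)$, the solution to \eqref{eq:main} converges in probability, in $\cC([0,T];H^{-1})$ and in $\cC([\tau,T];\cC^{-\kappa})$, to the solution of
\[
\partial_t\phi_0=(\lL_0-1)\phi_0-{:}P'(\phi_0){:}+\sqrt2\,\xi\;.
\]
\item[(ii)] For all $\kappa\in(0,1)$, the measures $\mu_\eps$ converge weakly on $\cC^{-\kappa}$ to the $P(\phi)_2$ measure $\mu_0\propto\exp(-\int{:}P(\phi){:})\,\nu_0$, where $\nu_0$ is the centred Gaussian measure with covariance $(1-\lL_0)^{-1}$.
\end{enumerate}
\end{thm}

To our knowledge, neither statement was known for any non-quadratic $V$, even when $P(y)=y^4$. Homogenisation of singular stochastic PDEs began with \cite{CX} and with Hairer and Singh \cite{HSi}, and was extended to more singular equations in \cite{CFX,CX2}. Renormalisation with random coefficients and on rough spaces is studied in \cite{CS,CY}. In all these works the principal part is linear. The same is true, to leading order, of the derivations of $\Phi^4_d$ and $P(\phi)_2$ from Kac models \cite{MWK,SW} and from phase coexistence models \cite{HX,FG}. In one dimension, Diehl, Gubinelli and Perkowski \cite{DGP} derived the KPZ equation from an anharmonic chain, whose increments are independent in equilibrium. For the $\nabla\phi$ model in higher dimensions, linear observables are covered by \cite{FS,NS,GOS,Mi}, and the planar maximum by \cite{BW,SWZ}. The closest result on polynomial observables that we know is that of Deuschel and Rodriguez \cite{DR}, on the square of the field in three dimensions. Theorem~\ref{th:wick} below gives the convergence of all renormalised powers in the plane.

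Several of our tools come from elsewhere. Appell polynomials serve as non-Gaussian Wick products in \cite{AT,HSh}. Inductive stochastic estimates based on a spectral gap inequality were developed in \cite{LOTT,HSt}. Proposition~\ref{pr:clt} is a version of the theorem of \cite{GOS}, and rests on the same link with a linear equation in a dynamic environment. The energy estimates follow \cite{MW,CX}, and the proof of (ii) is modelled on the variational method of \cite{BG}.

\begin{rmk}
If the $V_i$ are even and $P(y)=y^4/4$, then $P_\eps'(y)=y^3-3C_\eps y$ with $C_\eps=\E\psi_\eps(0,0)^2$, so only the mass is renormalised. In general the counterterms also involve the higher cumulants of $\psi_\eps(0,0)$. We never need their asymptotics, and this is why qualitative homogenisation and $V\in\cC^2$ suffice. Since the $V_i$ need not be even, tilted interfaces are included. We obtain no rate of convergence, and we do not treat the corresponding question for $\Phi^4_3$.
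\end{rmk}

\subsection*{Organisation of the article}

Section~\ref{sec:psi} deals with the renormalised powers of $\psi_\eps$. Section~\ref{sec:remainder} contains the uniform estimates for $u_\eps$, and Section~\ref{sec:convergence} the proof of Theorem~\ref{th:main}. The homogenisation statement used throughout is proved in Appendix~\ref{app:hom}, independently of the other sections. Appendix~\ref{app:ineq} collects inequalities.

\subsection*{Notations}

A \emph{lattice function} is a function on $\T^2$ which is constant on each cell $x+[0,\eps)^2$, $x\in\eps\Z^2$. We write $\Pi_\eps$ for averaging over cells, so that $\xi_\eps=\Pi_\eps\xi$. We write $\|\cdot\|_p$ and $\scal{\cdot,\cdot}$ for the $L^p(\T^2)$ norm and the $L^2(\T^2)$ product, and $L^p_\omega$ for moments.

On lattice functions, $\nabla_if=\eps^{-1}(f(\cdot+\eps e_i)-f)$, $\dv=-\nabla^*$ and $\Delta=\dv\nabla$. For limiting objects these symbols have their usual meaning. We set $\|f\|_{H^1_\eps}^2=\|f\|_2^2+\|\nabla f\|_2^2$, and $H^{-1}_\eps$ is the dual norm on lattice functions. It dominates the $H^{-1}(\T^2)$ norm. The norm $\|f\|_{BV}$ is the sum of $\|f\|_1$ and the total variation of $f$. For lattice functions it is comparable to $\|f\|_1+\|\nabla f\|_1$.

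Let $\pi_j$ denote averaging over dyadic squares of side $2^{-j}$, with $\pi_{-1}=0$. For $\kappa\in(0,1)$, the space $\cC^{-\kappa}$ is the completion of $L^\infty$ under
\[
\|g\|_{\cC^{-\kappa}}=\sup_{j\ge0}2^{-\kappa j}\|\pi_jg\|_\infty\;,
\]
which is equivalent to the usual $B^{-\kappa}_{\infty,\infty}$ norm. Constants in $\lesssim$ never depend on $\eps$.

\section{The stationary gradient part}\label{sec:psi}

The drift in the first equation of \eqref{eq:psi} is Lipschitz, and two solutions approach each other in $L^2$ at rate $e^{-t}$. So $\psi_\eps$ is a well-defined functional of $\xi$. It is reversible, with law $\nu_\eps$ at each time. This law is invariant under lattice translations and makes $\int\psi_\eps$ a centred Gaussian, so $\E\psi_\eps=0$ and $\psi_\eps^{\diamond1}=\psi_\eps$. The goal of this section is the next theorem.

\begin{thm}\label{th:wick}
For all $k\ge0$, $p\ge1$ and $\kappa\in(0,1)$,
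\begin{equation}\label{eq:wick}
\sup_\eps\E\|\psi_\eps^{\diamond k}(t)\|_{\cC^{-\kappa}}^p<\infty\;,\qquad
\lim_{\eps\to0}\E\|\psi_\eps^{\diamond k}(t)-\psi_0^{\diamond k}(t)\|_{\cC^{-\kappa}}^p=0\;,
\end{equation}
and both expectations are independent of $t$. Moreover, $\psi_\eps\to\psi_0$ in probability in $\cC([0,T];\cC^{-\kappa})$.
\end{thm}

Let $S_t=e^{t\Delta}$ be the lattice heat semigroup and $p_t$ its kernel with respect to Lebesgue measure. We use the standard bound $\|p_t\|_s\lesssim(t\wedge1)^{1/s-1}$ for $s\ge1$.

\begin{lem}\label{le:product}
Let $1<r<q\le2$, $\gamma=\frac1r-\frac1q$ and $p\ge2$. Let $Z$ be a random lattice function with $\|\scal{Z,f}\|_{L^p_\omega}\le K\|f\|_r$ for all deterministic lattice functions $f$. Then, for all such $f$ and $\delta\in[0,1]$,
\[
\|fZ\|_{L^p_\omega H^{-1}_\eps}\lesssim K\|f\|_q\;,\qquad
\|(1-S_\delta)(fZ)\|_{L^p_\omega H^{-1}_\eps}\lesssim K\delta^\gamma\|f\|_q\;.
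\]
\end{lem}

\begin{proof}
Let $\frac1s=\frac12+\gamma$. Then $r\le s<2$ and $\frac rq+\frac rs=1+\frac r2$. Minkowski's inequality, the hypothesis and Young's convolution inequality give
\[
\begin{split}
\|S_t(fZ)\|_{L^p_\omega L^2}^2&\le\int\|\scal{Z,fp_t(x-\cdot)}\|_{L^p_\omega}^2\dd x\le K^2\big\||f|^r*p_t^r\big\|_{2/r}^{2/r}\\
&\le K^2\|f\|_q^2\|p_t\|_s^2\lesssim K^2\|f\|_q^2\,(t\wedge1)^{2\gamma-1}\;.
\end{split}
\]
The first bound follows from $\|g\|_{H^{-1}_\eps}^2=2\int_0^\infty e^{-2t}\|S_tg\|_2^2\dd t$ and Minkowski's inequality. For the second, use in addition that $\|S_t(1-S_\delta)g\|_2\lesssim(1\wedge\frac\delta t)\|S_{t/2}g\|_2$, by the spectral theorem.
\end{proof}

For $\delta\in[0,1]$, let $A^\delta_{k,\eps}$ be the Appell polynomials of $(S_\delta\psi_\eps(0))(0)$, and put
\[
W^\delta_{k,\eps}=A^\delta_{k,\eps}\big(S_\delta\psi_\eps(0)\big)\;.
\]
In particular, $W^0_{k,\eps}=\psi_\eps^{\diamond k}(0)$.

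\begin{prop}\label{pr:induction}
For every $k\ge0$ and $q\in(1,2]$ there is $\theta>0$ such that, for all $p\ge2$,
\begin{equation}\label{eq:induction}
\|\scal{W^\delta_{k,\eps},f}\|_{L^p_\omega}\lesssim\|f\|_q\;,\qquad
\|\scal{W^\delta_{k,\eps}-W^0_{k,\eps},f}\|_{L^p_\omega}\lesssim\delta^\theta\|f\|_q\;,
\end{equation}
uniformly in $\delta\in[0,1]$ and $f\in L^q(\T^2)$. Consequently, for every $\kappa\in(0,1)$ there is $\theta>0$ such that, for all $p$,
\begin{equation}\label{eq:besov}
\|W^\delta_{k,\eps}\|_{L^p_\omega\cC^{-\kappa}}\lesssim1\;,\qquad
\|W^\delta_{k,\eps}-W^0_{k,\eps}\|_{L^p_\omega\cC^{-\kappa}}\lesssim\delta^\theta\;.
\end{equation}
\end{prop}

\begin{proof}
We drop the index $\eps$. Since $\Pi_\eps$ contracts $L^q$, we may take $f$ to be a lattice function. We argue by induction on $k$, simultaneously for all $q$. The case $k=0$ is trivial.

For $k\ge1$, both random variables in \eqref{eq:induction} are centred, by \eqref{eq:appell} and translation invariance. Their $L^2$-gradients with respect to $\psi_\eps(0)$ are
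\[
\begin{split}
D\scal{W_k^\delta,f}&=kS_\delta(fW^\delta_{k-1})\;,\\
D\scal{W_k^\delta-W_k^0,f}&=kS_\delta\big(f(W^\delta_{k-1}-W^0_{k-1})\big)-k(1-S_\delta)(fW^0_{k-1})\;.
\end{split}
\]
By the Poincar\'e inequality \eqref{eq:poincare}, it suffices to bound these in $L^p_\omega H^{-1}_\eps$. Now $S_\delta$ contracts $H^{-1}_\eps$. So Lemma~\ref{le:product} and the induction hypothesis, with any exponent $r\in(1,q)$, give \eqref{eq:induction}.

For \eqref{eq:besov}, choose $q$ with $2(1-\frac1q)\le\frac\kappa2$. For a dyadic square $Q$ of side $2^{-j}$, the function $f_Q=|Q|^{-1}\mathbf 1_Q$ has $\|f_Q\|_q\le2^{\kappa j/2}$. Insert \eqref{eq:induction} into
\[
\|g\|_{\cC^{-\kappa}}^p\le\sum_{j\ge0}2^{-\kappa jp}\sum_{Q\text{ of side }2^{-j}}|\scal{g,f_Q}|^p\;.
\]
The resulting series converges for $p>4/\kappa$, which is enough.
\end{proof}

So far only convexity has been used. Homogenisation enters through linear observables.

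\begin{prop}\label{pr:clt}
For all $f\in L^2(\T^2)$ and $p\ge1$, we have $\scal{\psi_\eps(0)-\psi_0(0),f}\to0$ in $L^p_\omega$.
\end{prop}

\begin{proof}
By \eqref{eq:induction} with $k=1$, we may assume that $f$ is smooth and $p=2$. The drift in \eqref{eq:psi} is $\cC^1$, has bounded derivative and is strictly dissipative. Hence $\scal{\psi_\eps(0),f}$ is Malliavin differentiable with derivative $\sqrt2z_\eps$, where $z_\eps$ solves the adjoint linearised equation
\[
-\partial_sz_\eps=\dv(a_\eps[0]\nabla z_\eps)-z_\eps\quad(s<0)\;,\qquad z_\eps(0)=\Pi_\eps f\;.
\]
The derivative of $\scal{\psi_0(0),f}$ is $\sqrt2z_0$, with $z_0(s)=e^{|s|(\lL_0-1)}f$. Both variables are centred, so the Gaussian Poincar\'e inequality yields
\[
\E\scal{\psi_\eps(0)-\psi_0(0),f}^2\le2\,\E\int_{-\infty}^0\|z_\eps(s)-z_0(s)\|_2^2\dd s\;.
\]
We have $\|z_\eps(s)\|_2\le e^{s}\|f\|_2$. It is therefore enough to show that $z_\eps\to z_0$ in $L^2(I\times\T^2)$ for every $I=[-T,0]$, almost surely along any subsequence provided by Theorem~\ref{th:hom}.

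Take $h\in\cC^\infty(I\times\T^2)$, and let $w_\eps$ solve
\[
\partial_sw_\eps=\dv(a_\eps[0]\nabla w_\eps)-w_\eps+\Pi_\eps h\;,\qquad w_\eps(-T)=0\;.
\]
By the maximum principle and the energy inequality, Proposition~\ref{pr:compact} applies to both $w_\eps$ and $z_\eps$. By Theorem~\ref{th:hom}, every limit point of $w_\eps$ equals the solution $w_0$ of $\partial_sw_0=(\lL_0-1)w_0+h$ with $w_0(-T)=0$. Thus
\[
\int_I\scal{z_\eps,h}\dd s=\scal{w_\eps(0),f}\longrightarrow\scal{w_0(0),f}=\int_I\scal{z_0,h}\dd s\;.
\]
Since $\{z_\eps\}$ is relatively compact in $L^2(I\times\T^2)$, it converges to $z_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:wick}]
The pair $(\psi_\eps,\psi_0)$ is stationary, so we take $t=0$. The uniform bound is contained in \eqref{eq:besov}.

Fix $\delta>0$. The lattice heat kernel at time $\delta$ converges in $L^2$ to the continuous one, as one sees from its Fourier series. By Proposition~\ref{pr:clt} and \eqref{eq:induction}, $S_\delta\psi_\eps(0)\to e^{\delta\Delta}\psi_0(0)$ in every $L^p_\omega$ at each point, and hence in every $L^p(\Omega\times\T^2)$. In particular the coefficients of $A^\delta_{k,\eps}$ converge. It follows that $W^\delta_{k,\eps}$ converges in $L^p(\Omega\times\T^2)$ to the $k$-th Wick power $W^\delta_{k,0}$ of the Gaussian field $e^{\delta\Delta}\psi_0(0)$.

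Since $L^p\subset\cC^{-\kappa}$ for $p>2/\kappa$, this convergence also holds in $L^p_\omega\cC^{-\kappa}$. As $\delta\to0$, $W^\delta_{k,0}$ converges to $\psi_0^{\diamond k}(0)$ in the same space, by the definition of Wick powers. The second bound in \eqref{eq:besov} is uniform in $\eps$, and \eqref{eq:wick} follows.

For the last claim we use the forward--backward decomposition \cite{LZ}. Write the equation for $\scal{\psi_\eps,f}$ on $[s,t]$, and subtract the same equation for the time-reversed process. The drifts cancel. So $2\scal{\psi_\eps(t)-\psi_\eps(s),f}$ is a difference of two centred Gaussians, each with variance at most $2|t-s|\|f\|_2^2$. Combined with \eqref{eq:induction}, this gives for a dyadic square $Q$ of side $\ell$ and any $\gamma\in(0,1)$
\[
\|\scal{\psi_\eps(t)-\psi_\eps(s),f_Q}\|_{L^p_\omega}\lesssim\ell^{-\gamma}\wedge\big(|t-s|^{1/2}\ell^{-1}\big)\le|t-s|^{\gamma/2}\ell^{-2\gamma}\;.
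\]
Take $\gamma=\kappa/4$ and sum over squares as before, to get $\|\psi_\eps(t)-\psi_\eps(s)\|_{L^p_\omega\cC^{-\kappa}}\lesssim|t-s|^{\kappa/8}$. Kolmogorov's criterion gives a H\"older bound in time which is uniform in $\eps$. With convergence at fixed times, this proves the claim.
\end{proof}

\section{The remainder equation}\label{sec:remainder}

This section is deterministic. We fix $T>0$ and a sequence $\eps\to0$ along which
\begin{equation}\label{eq:data}
\sup_\eps\Big(\|u_\eps(0)\|_{\cC^{-\kappa}}+\sum_{j=0}^{2n-1}\|\psi_\eps^{\diamond j}\|_{L^p([0,T];\cC^{-\kappa})}\Big)<\infty
\quad\text{for all }\kappa\in(0,1),\ p<\infty\;.
\end{equation}
For fixed $\eps$, \eqref{eq:u} is a finite system of ODEs with dissipative leading term, so it has a global solution. Write $u_\eps=v_\eps+Y_\eps$, where
\[
\partial_tv_\eps=\dv(a_\eps[u_\eps]\nabla v_\eps)-v_\eps\;,\qquad v_\eps(0)=u_\eps(0)\;.
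\]
We will prove the following bounds.

\begin{thm}\label{th:apriori}
Assume \eqref{eq:data}. For all $p\ge2$, $\beta>0$, integers $m\ge1$ and $t\in(0,T]$,
\begin{gather}
\|v_\eps(t)\|_p\lesssim t^{-\beta}\;,\qquad\int_t^T\|v_\eps\|_{H^1_\eps}^2\dd s\lesssim t^{-\beta}\;,\qquad\int_0^t\|v_\eps\|_{H^1_\eps}\dd s\lesssim t^{1/4}\;,\label{eq:v}\\
\|Y_\eps(t)\|_{2m}^{2m}\lesssim t^{1/2}\;,\qquad\int_0^T\|Y_\eps\|_{H^1_\eps}^2\dd s\lesssim1\;.\label{eq:Y}
\end{gather}
\end{thm}

\subsection{The initial layer}

We need a smoothing estimate that uses nothing about the coefficient except ellipticity. It comes from a differential inequality in the spirit of Nash \cite{Na}.

\begin{lem}\label{le:nash}
There is $\vartheta=\vartheta(c_-,c_+)>0$ with the following property. Let $a$ be a measurable, time-dependent, diagonal lattice coefficient with $c_-\le a\le c_+$, and let $\partial_tv=\dv(a\nabla v)-v$. Then, for $p\ge2$, $\kappa\in(0,1)$ with $\kappa<2\vartheta/p$, and $t\le T$,
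\[
\|v(t)\|_p\lesssim t^{-\kappa/2}\|v(0)\|_{\cC^{-\kappa}}\;.
\]
\end{lem}

\begin{proof}
First let $z\neq0$ be a solution with $\|z(0)\|_\infty\le1$ and $\|z(0)\|_{H^{-1}_\eps}\le r$. Put $E=\|z\|_2^2$ and $M=\|z\|_{H^{-1}_\eps}$. Then
\[
-E'\ge c\|z\|_{H^1_\eps}^2\;,\qquad M'\le C\|z\|_{H^1_\eps}\;,\qquad E\le M\|z\|_{H^1_\eps}\;.
\]
Hence $M'/M\le C\|z\|_{H^1_\eps}^2/E\le-C_0E'/E$. So $ME^{C_0}$ is non-increasing, and is at most $r$. This gives $-E'\ge cE^2/M^2\ge cr^{-2}E^{2+2C_0}$, and therefore $E(t)\lesssim(r^2/t)^\vartheta$ with $\vartheta=(1+2C_0)^{-1}$. The maximum principle gives $\|z(t)\|_\infty\le1$, so
\begin{equation}\label{eq:nash}
\|z(t)\|_p\lesssim1\wedge(r^2/t)^{\vartheta/p}\;.
\end{equation}

Now assume $\|v(0)\|_{\cC^{-\kappa}}=1$. Write $v(0)=\sum_{j\ge0}\Pi_\eps d_j$ with $d_j=(\pi_j-\pi_{j-1})v(0)$, so that $\|d_j\|_\infty\lesssim2^{\kappa j}$. For a lattice function $f$, \eqref{eq:bv} gives
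\[
|\scal{d_j,f}|=|\scal{d_j,f-\pi_{j-1}f}|\lesssim2^{\kappa j}2^{-j}\|f\|_{H^1_\eps}\;.
\]
Applying \eqref{eq:nash} to each piece, with $r$ of order $2^{-j}$, we obtain
\[
\|v(t)\|_p\lesssim\sum_{j\ge0}2^{\kappa j}\big(1\wedge(4^jt)^{-\vartheta/p}\big)\lesssim t^{-\kappa/2}\;.\qedhere
\]
\end{proof}

\subsection{A priori bounds}

For an integer $m\ge1$ and a lattice function $Y$, set $R=2m+2n-2$ and
\[
\dD_m(Y)=1+\|Y\|_R^R+\sum_{i=1}^2\int\big(|Y|+|Y(\cdot+\eps e_i)|\big)^{2m-2}|\nabla_iY|^2\;.
\]

\begin{lem}\label{le:coercive}
Let $p=4nR$, $\kappa=\frac1{8nR}$, $0\le l\le2n-1$ and $0\le k\le2n-2$. For every $\lambda>0$ there is $C_\lambda$ such that, for all lattice functions $g,v,Y$,
\[
|\scal{g,v^lY^{2m-1+k}}|\le\lambda\dD_m(Y)+C_\lambda\|g\|_{\cC^{-\kappa}}^{2R}(1+\|v\|_p)^{4nR}(1+\|\nabla v\|_2)^{1/8}\;.
\]
\end{lem}

\begin{proof}
Write $\dD=\dD_m(Y)$, $r=2m-1+k$, $f=v^lY^r$ and $G=(1+\|v\|_p)^{2n}$. Since $r\le R-1$, H\"older's inequality gives
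\[
\|f\|_1\le G\,\dD^{1-1/R}\;.
\]
We have $\|Y^m\|_{H^1_\eps}^2\lesssim\dD$. So \eqref{eq:sobolev} gives $\|Y\|_s\lesssim\dD^{1/(2m)}$ for every finite $s$. Next,
\[
\nabla_if=(\nabla_iv^l)\,Y^r(\cdot+\eps e_i)+v^l\,\nabla_iY^r\;.
\]
The first term has $L^1$ norm $\lesssim G\|\nabla v\|_2\dD^{r/(2m)}$. In the second, $|\nabla_iY^r|\lesssim y^{r-m}\cdot y^{m-1}|\nabla_iY|$, where $y=|Y|+|Y(\cdot+\eps e_i)|$. H\"older's inequality with exponents $4,4,2$ bounds its $L^1$ norm by a multiple of $G\,\dD^{(r-m)/(2m)}\dD^{1/2}$. As $r\le2mn$, we get
\[
\|f\|_{BV}\lesssim G(1+\|\nabla v\|_2)\dD^n\;.
\]
Proposition~\ref{pr:duality} now yields
\[
|\scal{g,f}|\lesssim\|g\|_{\cC^{-\kappa}}G(1+\|\nabla v\|_2)^\kappa\,\dD^{1-\frac1R+n\kappa}\;.
\]
The last exponent is at most $1-\frac1{2R}$, and $2R\kappa\le\frac18$. We conclude by Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:apriori}]
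The first bound in \eqref{eq:v} is Lemma~\ref{le:nash} with $\kappa$ small. The second follows from the energy inequality $\int_t^T\|v_\eps\|_{H^1_\eps}^2\lesssim\|v_\eps(t)\|_2^2$. By Cauchy--Schwarz, $\int_{t/2}^t\|v_\eps\|_{H^1_\eps}\lesssim t^{1/4}$, and summing over dyadic intervals gives the third.

The function $Y_\eps$ vanishes at time $0$ and solves
\[
\partial_tY_\eps=\dv(a_\eps[u_\eps]\nabla Y_\eps)-Y_\eps-2nc_{2n}Y_\eps^{2n-1}-\sum c_{jlk}\,\psi_\eps^{\diamond j}v_\eps^lY_\eps^k\;.
\]
The constants $c_{jlk}$ depend only on $P$, and the sum runs over $j+l+k\le2n-1$ with $k\le2n-2$. Test against $Y_\eps^{2m-1}$, and use
\[
(y-y')(y^{2m-1}-y'^{\,2m-1})\gtrsim(|y|+|y'|)^{2m-2}(y-y')^2\;.
\]
Lemma~\ref{le:coercive} with $\lambda$ small gives
\[
\frac{\rm d}{{\rm d}t}\|Y_\eps\|_{2m}^{2m}+\dD_m(Y_\eps)\lesssim
\sum_{j=0}^{2n-1}\|\psi_\eps^{\diamond j}\|_{\cC^{-\kappa}}^{2R}\,(1+\|v_\eps\|_p)^{4nR}\,(1+\|\nabla v_\eps\|_2)^{1/8}\;,
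\]
where the term $j=0$ absorbs constants. By \eqref{eq:data} and \eqref{eq:v}, each of the three factors on the right is bounded in $L^8([0,T])$. The right hand side is thus bounded in $L^2([0,T])$. Integration in time proves \eqref{eq:Y}, with $m=1$ for the second bound.
\end{proof}

\section{Convergence}\label{sec:convergence}

We first specify the class in which the limit is identified. Fix a realisation for which $u_0(0)\in\cC^{-\kappa}$ and $\psi_0^{\diamond j}\in L^p([0,T];\cC^{-\kappa})$ for all $\kappa$, $p$ and $j$. Let $v_0(t)=e^{t(\lL_0-1)}u_0(0)$. It obeys the continuum version of \eqref{eq:v}. We call $u=v_0+Y$ an \emph{energy solution} if
\[
Y\in L^2([0,T];H^1)\cap\bigcap_{p<\infty}L^\infty([0,T];L^p)\;,\qquad\lim_{t\to0}\|Y(t)\|_2=0\;,
\]
and the equation in \eqref{eq:u0} holds in distributions on $(0,T)\times\T^2$. Products are defined by $\scal{gu^k,f}=\scal{g,u^kf}$, using Proposition~\ref{pr:duality}. The Da Prato--Debussche solution has $Y\in\cC([0,T];\cC^1)$ and $Y(0)=0$, so it is an energy solution.

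By H\"older's inequality and \eqref{eq:sobolev}, we have $\|u^kf\|_1\lesssim\|f\|_2$ and $\|u^kf\|_{BV}\lesssim(1+\|\nabla u\|_2)\|f\|_{H^1}$, with constants depending on a high $L^p$ norm of $u$. Hence
\begin{equation}\label{eq:force}
|\scal{g,u^kf}|\lesssim\|g\|_{\cC^{-1/2}}(1+\|\nabla u\|_2)^{1/2}\|f\|_2^{1/2}\|f\|_{H^1}^{1/2}\;.
\end{equation}
The same bound holds for lattice functions, with $H^1_\eps$ in place of $H^1$.

\begin{lem}\label{le:unique}
There is at most one energy solution.
\end{lem}

\begin{proof}
Let $w=Y-\bar Y$ be the difference of two of them. By \eqref{eq:force}, $\partial_tw\in L^2([\tau,T];H^{-1})$ for every $\tau>0$. We may therefore test with $w$, which gives
\[
\frac{\rm d}{{\rm d}t}\|w\|_2^2+\|w\|_{H^1}^2\lesssim\sum_{j=0}^{2n-1}|\scal{\psi_0^{\diamond j},Q_jw^2}|\;.
\]
Here the $Q_j$ are polynomials in $(v_0,Y,\bar Y)$ of degree at most $2n-2$. Put
\[
G=(1+\|v_0\|_{12n}+\|Y\|_{12n}+\|\bar Y\|_{12n})^{2n}\;,\qquad H=1+\|\nabla v_0\|_2+\|\nabla Y\|_2+\|\nabla\bar Y\|_2\;.
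\]
Then $G\in L^p([0,T])$ for all finite $p$, and $H\in L^1([0,T])$. Also $\|Q_j\|_4\lesssim G$ and $\|\nabla Q_j\|_{3/2}\lesssim GH$. Using $\|w\|_4^2\lesssim\|w\|_2\|w\|_{H^1}$ and $\|w\|_6\lesssim\|w\|_{H^1}$, we find
\[
\|Q_jw^2\|_1\lesssim G\|w\|_2\|w\|_{H^1}\;,\qquad\|Q_jw^2\|_{BV}\lesssim GH\|w\|_{H^1}^2\;.
\]
Proposition~\ref{pr:duality} with $\kappa=\frac15$ and Young's inequality give
\[
\frac{\rm d}{{\rm d}t}\|w\|_2^2\lesssim\sum_j\big(G\|\psi_0^{\diamond j}\|_{\cC^{-1/5}}\big)^{5/2}H^{1/2}\,\|w\|_2^2\;.
\]
The coefficient is integrable on $[0,T]$, and $\|w(\tau)\|_2\to0$ as $\tau\to0$. Gronwall's lemma shows that $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(i)]
As in \cite{CX}, we obtain limit points by compactness and then show that they solve the homogenised equation. It suffices to prove that every sequence $\eps\to0$ has a subsequence along which the convergence holds almost surely.

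\medskip\noindent\textit{Step 1.}
By Theorem~\ref{th:wick}, Fubini's theorem and a diagonal argument, there is a subsequence along which, almost surely and for all $\kappa$, $p$ and $j\le2n-1$,
\[
\begin{gathered}
\psi_\eps^{\diamond j}\to\psi_0^{\diamond j}\ \text{ in }L^p([0,T];\cC^{-\kappa})\;,\qquad
\psi_\eps\to\psi_0\ \text{ in }\cC([0,T];\cC^{-\kappa})\;,\\
u_\eps(0)\to u_0(0)\ \text{ in }\cC^{-\kappa}\;.
\end{gathered}
\]
We may assume that the conclusion of Theorem~\ref{th:hom} holds as well. Fix such a realisation. Then \eqref{eq:data} is satisfied.

Let $I=[\tau,T]$ with $\tau>0$. By Theorem~\ref{th:apriori}, $u_\eps$ and $v_\eps$ are bounded in $L^2(I;H^1_\eps)$ and in every $L^\infty(I;L^p)$. Write \eqref{eq:u} as $\partial_tu_\eps=\dv(a_\eps[u_\eps]\nabla u_\eps)+F_\eps$. The function $\|\psi_\eps^{\diamond j}\|_{\cC^{-1/2}}(1+\|\nabla u_\eps\|_2)^{1/2}$ is bounded in $L^2(I)$. So \eqref{eq:force} shows that $F_\eps$ satisfies \eqref{eq:F}.

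In particular, for smooth $f$, the time derivatives of $\scal{u_\eps,f}$ and $\scal{v_\eps,f}$ are bounded in $L^2(I)$. By Proposition~\ref{pr:compact}, any subsequence has a further subsequence along which $u_\eps\to u$ and $v_\eps\to v$ in $\cC(I;\cC^{-\kappa})$ and in $L^p(I\times\T^2)$, for all $\tau,\kappa,p$.

\medskip\noindent\textit{Step 2.}
We identify the limit. Theorem~\ref{th:hom} gives, in distributions on $(0,T)\times\T^2$,
\[
\dv(a_\eps[u_\eps]\nabla u_\eps)\to\lL_0u\;,\qquad\dv(a_\eps[u_\eps]\nabla v_\eps)\to\lL_0v\;.
\]
By the last bound in \eqref{eq:v}, $\|v_\eps(t)-u_\eps(0)\|_{H^{-1}}\lesssim t^{1/4}$. Hence $v=v_0$.

For the nonlinear terms, let $\zeta$ be a smooth test function supported in $I\times\T^2$. Put $f_\eps=u_\eps^k\,\Pi_\eps\zeta$ and $f=u^k\zeta$. Then $f_\eps\to f$ in $L^2(I;L^1)$, and both are bounded in $L^2(I;BV)$. By Proposition~\ref{pr:duality}, both terms on the right of
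\[
\scal{\psi_\eps^{\diamond j},f_\eps}-\scal{\psi_0^{\diamond j},f}=\scal{\psi_\eps^{\diamond j}-\psi_0^{\diamond j},f_\eps}+\scal{\psi_0^{\diamond j},f_\eps-f}
\]
tend to zero in $L^1(I)$. So $u$ solves the equation in \eqref{eq:u0}. The function $Y=u-v_0$ inherits the bounds \eqref{eq:Y}, which makes $u$ an energy solution. By Lemma~\ref{le:unique}, $u=u_0$.

\medskip\noindent\textit{Step 3.}
Since the limit point is unique, $u_\eps\to u_0$ in $\cC([\tau,T];\cC^{-\kappa})$ along the whole subsequence chosen at the start of Step~1. By \eqref{eq:v} and \eqref{eq:Y}, $\|u_\eps(t)-u_\eps(0)\|_{H^{-1}}\lesssim t^{1/4}$ uniformly in $\eps$. As $\cC^{-\kappa}\subset H^{-1}$, the convergence also holds in $\cC([0,T];H^{-1})$. Adding $\psi_\eps\to\psi_0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(ii)]
Let $U_\eps(\phi)=\int P_\eps(\phi)$. By Theorem~\ref{th:wick}, the pair $(\psi_\eps(0),U_\eps(\psi_\eps(0)))$ converges in probability in $\cC^{-\kappa}\times\R$ to $(\psi_0(0),\int{:}P(\psi_0(0)){:})$. It therefore suffices to show that $e^{-U_\eps}$ is uniformly integrable under $\nu_\eps$. We prove that $\nu_\eps(e^{-2U_\eps})$ is bounded.

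Let $\rho\propto e^{-2U_\eps}\nu_\eps$ be a probability measure, so that
\[
\log\nu_\eps(e^{-2U_\eps})=-2\rho(U_\eps)-\Ent(\rho|\nu_\eps)\;.
\]
By \eqref{eq:talagrand}, there are random fields $\psi\sim\nu_\eps$ and $\psi+u\sim\rho$ with $\Ent(\rho|\nu_\eps)\ge c\,\E\|u\|_{H^1_\eps}^2$. By \eqref{eq:binomial}, $U_\eps(\psi+u)$ equals $c_{2n}\|u\|_{2n}^{2n}$ plus a fixed linear combination of terms $\scal{\psi^{\diamond j},u^k}$ with $j\le2n$ and $k\le2n-1$. For $k=0$, such a term is bounded by $\|\psi^{\diamond j}\|_{\cC^{-\kappa}}$. For $k\ge1$, apply Lemma~\ref{le:coercive} with $m=1$, $l=0$ and $v=0$. This gives, with the value of $\kappa$ from that lemma,
\[
-2U_\eps(\psi+u)-c\|u\|_{H^1_\eps}^2\le C\sum_{j=0}^{2n}\|\psi^{\diamond j}\|_{\cC^{-\kappa}}^{4n}\;.
\]
The expectation of the right hand side is bounded uniformly in $\eps$ by Theorem~\ref{th:wick}.
\end{proof}

\appendix

\section{Corrector and flux estimates}\label{app:hom}

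\begin{thm}\label{th:hom}
Every sequence $\eps\to0$ has a subsequence along which the following holds almost surely. Let $I$ be a compact interval. Let $u_\eps,z_\eps,F_\eps$ be any time-dependent lattice functions such that $\nabla u_\eps$ and $\nabla z_\eps$ are bounded in $L^2(I\times\T^2)$, $z_\eps\to z$ in $L^2(I\times\T^2)$, and
\[
\partial_tz_\eps=\dv(a_\eps[u_\eps]\nabla z_\eps)+F_\eps\;.
\]
Assume also that, for all time-dependent lattice functions $f$,
\begin{equation}\label{eq:F}
\Big|\int_I\scal{F_\eps,f}\dd t\Big|\lesssim\|f\|_{L^2(I;L^2)}^{1/2}\|f\|_{L^2(I;H^1_\eps)}^{1/2}\;.
\end{equation}
Then $\dv(a_\eps[u_\eps]\nabla z_\eps)\to\lL_0z$ in distributions on the interior of $I\times\T^2$.
\end{thm}

In the next two lemmas we use the unit lattice. Let $(B(x))_{x\in\Z^2}$ be independent two-sided Brownian motions. Their increments define a probability space on which the shifts of $\R\times\Z^2$ act ergodically. A field is called \emph{stationary} if it is a functional of these increments that commutes with the shifts.

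For a box $\Lambda$ of side $N$, viewed as a torus, and $m\in[N^{-2},1]$, let $\eta^{m,\Lambda}$ be the time-stationary solution to
\[
{\rm d}\eta=\big(\dv V'(\nabla\eta)-m\eta\big)\dd t+\sqrt2\dd B\quad\text{on }\Lambda\;.
\]
It is centred, and the Brascamp--Lieb inequality gives
\begin{equation}\label{eq:log}
\E\,\eta^{m,\Lambda}(t,x)^2\lesssim(mN^2)^{-1}+\log(2/m)\lesssim\log(2/m)\;.
\end{equation}
The first lemma constructs the infinite volume gradient dynamics of \cite{FS} in the form that we need.

\begin{lem}\label{le:local}
There is a stationary, square integrable field $g=(g_1,g_2)$ such that
\[
\lim_{N\to\infty}N^{-2}\sum_{x\in\Lambda}\E\big|\nabla\eta^{N^{-2},\Lambda}(t,x)-g(t,x)\big|^2=0\;.
\]
\end{lem}

\begin{proof}
Let $m'\in[m/2,m]$ with $m'\ge N^{-2}$, and let $w=\eta^{m,\Lambda}-\eta^{m',\Lambda}$. Then
\[
\partial_tw=\dv(a\nabla w)-m\eta^{m,\Lambda}+m'\eta^{m',\Lambda}
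\]
for some $c_-\le a\le c_+$. Multiply by $w$ and take expectations. Invariance in time and on the torus, together with \eqref{eq:log}, gives $\E|\nabla w|^2\lesssim m\log(2/m)$. Summing over a geometric sequence of masses, we get
\begin{equation}\label{eq:mass}
\E|\nabla\eta^{m,\Lambda}-\nabla\eta^{m',\Lambda}|^2\lesssim m\log(2/m)\qquad\text{for all }N^{-2}\le m'\le m\;.
\end{equation}

Now fix $m$, and let $\Lambda,\Lambda'$ both contain $\{|x-x_0|_\infty\le L+1\}$. On $\{|x-x_0|_\infty\le L\}$, the difference $w=\eta^{m,\Lambda}-\eta^{m,\Lambda'}$ solves $\partial_tw=\dv(a\nabla w)-mw$. Test on this set against $\rho^2w$, where $\rho(x)=e^{-\gamma|x-x_0|_\infty}$. On each bond $\{x,y\}$ we use
\[
(w_y-w_x)(\rho_y^2w_y-\rho_x^2w_x)\ge-w_xw_y(\rho_y-\rho_x)^2\;.
\]
If $\gamma$ is a small multiple of $\sqrt m$, these errors are absorbed by the mass term. The bonds leaving the set are controlled by \eqref{eq:log}. Time stationarity then gives $\E w(t,x_0)^2\le C_mLe^{-2\gamma L}$.

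Thus $\eta^{m,\Lambda}$ converges in $L^2_\omega$, as $\Lambda\uparrow\Z^2$, to a stationary field $\eta^m$. The error is small at all sites far from $\partial\Lambda$. By \eqref{eq:mass}, $\nabla\eta^m$ converges in $L^2_\omega$ to a stationary field $g$ as $m\to0$. The claim follows from the triangle inequality, by sending first $N\to\infty$ and then $m\to0$.
\end{proof}

Let $a=V''(g)$, a diagonal matrix. We identify stationary fields with elements of $L^2_\omega$. On this space $\partial_t$ is skew-adjoint, and it commutes with the bounded operators $\nabla_i$. For $\lambda>0$, the operator $\lambda-\dv(a\nabla)$ is bounded and coercive. So for each $e\in\R^2$ there is a unique stationary solution to
\begin{equation}\label{eq:corrector}
\lambda\chi_\lambda-\partial_t\chi_\lambda-\dv\big(a(e+\nabla\chi_\lambda)\big)=0\;.
\end{equation}

\begin{lem}\label{le:corrector}
As $\lambda\to0$, we have $\lambda\E\chi_\lambda^2\to0$, and $\nabla\chi_\lambda$ converges in $L^2_\omega$ to a centred field $\Theta^e$. This field satisfies $\E[a(e+\Theta^e)\cdot\Theta^e]=0$.
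\end{lem}

\begin{proof}
Testing \eqref{eq:corrector} with $\chi_\lambda$ gives
\begin{equation}\label{eq:corr_energy}
\lambda\E\chi_\lambda^2+\E[a(e+\nabla\chi_\lambda)\cdot\nabla\chi_\lambda]=0\;.
\end{equation}
So $\nabla\chi_\lambda$ is bounded. Let $\Theta$ be a weak limit point, and let $J_\delta$ be the spectral projection of $\nabla^*\nabla$ onto $[\delta,\infty)$. It commutes with $\partial_t$ and $\nabla$. Along the same sequence, $J_\delta\chi_\lambda$ converges weakly to some $\chi^\delta$ with $\nabla\chi^\delta=J_\delta\Theta$. Since $\partial_t$ is closed,
\[
\partial_t\chi^\delta=-J_\delta\dv\big(a(e+\Theta)\big)\;.
\]
Testing with $\chi^\delta$ gives $\E[a(e+\Theta)\cdot J_\delta\Theta]=0$. As a weak limit of gradients, $\Theta$ is orthogonal to the kernel of $\nabla^*\nabla$. Hence $J_\delta\Theta\to\Theta$ as $\delta\to0$, and $\E[a(e+\Theta)\cdot\Theta]=0$.

The same argument, applied to the difference of two limit points, shows that they coincide. Finally, by \eqref{eq:corr_energy},
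\[
\lambda\E\chi_\lambda^2+\E[a(\nabla\chi_\lambda-\Theta)\cdot(\nabla\chi_\lambda-\Theta)]
=\E[-ae\cdot\nabla\chi_\lambda-2a\nabla\chi_\lambda\cdot\Theta+a\Theta\cdot\Theta]\;,
\]
and the right hand side tends to $-\E[a(e+\Theta)\cdot\Theta]=0$.
\end{proof}

We define
\begin{equation}\label{eq:ahat}
be=\E[a(e+\Theta^e)]\;,\qquad\widehat a=\tfrac12(b+b^{\mathsf T})\;.
\end{equation}
By Lemma~\ref{le:corrector}, $e\cdot\widehat ae=\E[a(e+\Theta^e)\cdot(e+\Theta^e)]$. Jensen's inequality then gives $\widehat a\ge c_-$, and Cauchy--Schwarz in \eqref{eq:ahat} gives $\widehat a\le c_+$.

\begin{proof}[Proof of Theorem~\ref{th:hom}]
We use Tartar's oscillating test functions \cite{Ta}. Identify $\T^2$ with $[0,1)^2$, and let $\Lambda=\{0,\dots,N-1\}^2$. After diffusive rescaling, $\xi_\eps$ provides Brownian motions on $\Lambda$ for which $\psi_\eps(t,x)=\eta^{\eps^2,\Lambda}(t/\eps^2,x/\eps)$. For each $\eps$, we complete them by independent ones on $\Z^2\setminus\Lambda$, enlarging the probability space.

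For a stationary field $h$, write $h^\eps(t,x)=h(t/\eps^2,\lfloor x/\eps\rfloor)$. For $e\in\{e_1,e_2\}$, put
\[
X_\eps=\eps(\chi_{\eps^2})^\eps\;,\qquad q_\eps=a^\eps(e+\nabla X_\eps)\;.
\]
Then \eqref{eq:corrector} becomes $\partial_tX_\eps=X_\eps-\dv q_\eps$.

By Lemmas~\ref{le:local} and~\ref{le:corrector}, the fields $\eps\nabla\psi_\eps-g^\eps$, $X_\eps$ and $\nabla X_\eps-(\Theta^e)^\eps$ tend to zero in $L^2(\Omega\times I\times\T^2)$. By the mean ergodic theorem, $\int h^\eps\zeta\to\E h\int\zeta$ in $L^1_\omega$ for every integrable stationary $h$ and continuous $\zeta$. We apply this to $|g|^2$, to $a(e+\Theta^e)$, and to $|\Theta^e|^2\mathbf 1_{|\Theta^e|\ge K}$ for integers $K\ge0$. A diagonal argument then gives a subsequence along which, almost surely and on every $I\times\T^2$:
\begin{itemize}
\item $\eps\nabla\psi_\eps-g^\eps\to0$ in $L^2$, and $g^\eps$ is bounded in $L^2$;
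\item $X_\eps\to0$ in $L^2$, and $|\nabla X_\eps|^2$ is uniformly integrable;
\item $q_\eps\to be$ weakly in $L^2$.
\end{itemize}

Fix such a realisation, and let $u_\eps,z_\eps,F_\eps$ be as in the statement. Since $\eps\nabla u_\eps\to0$ in $L^2$ and $V''$ is continuous, $a_\eps[u_\eps]-a^\eps\to0$ in measure. This difference is also bounded, so
\begin{equation}\label{eq:stable}
(a_\eps[u_\eps]-a^\eps)(e+\nabla X_\eps)\to0\quad\text{in }L^2\;.
\end{equation}

Let $\sigma$ be a weak limit point in $L^2$ of $\sigma_\eps=a_\eps[u_\eps]\nabla z_\eps$. Let $\zeta$ be smooth and compactly supported in the interior of $I\times[0,1]^2$, and put $\zeta_\eps=\Pi_\eps\zeta$. Integrating $\frac{\rm d}{{\rm d}t}\scal{z_\eps,\zeta_\eps X_\eps}$ over $I$ gives
\[
0=\int_I\Big(\scal{F_\eps,\zeta_\eps X_\eps}+\scal{z_\eps,(\partial_t\zeta_\eps+\zeta_\eps)X_\eps}-\scal{\sigma_\eps,\nabla(\zeta_\eps X_\eps)}+\scal{\nabla(\zeta_\eps z_\eps),q_\eps}\Big)\dd t\;.
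\]
The first two terms vanish in the limit, by \eqref{eq:F} and because $X_\eps\to0$ in $L^2$. In the other two we use $\nabla_i(\zeta_\eps f)=\zeta_\eps\nabla_if+f(\cdot+\eps e_i)\nabla_i\zeta_\eps$. This gives
\[
0=\int_I\Big(\scal{\zeta_\eps\nabla z_\eps,q_\eps}-\scal{\zeta_\eps\sigma_\eps,\nabla X_\eps}+\scal{z\nabla\zeta,be}\Big)\dd t+o(1)\;.
\]
By \eqref{eq:stable}, the first two terms combine to $\int_I\scal{\zeta_\eps\sigma_\eps,e}\dd t+o(1)$. Hence $\int\zeta\,\sigma\cdot e=-\int z\,\nabla\zeta\cdot be$. Since $\nabla z\in L^2$, we conclude that $\sigma=b^{\mathsf T}\nabla z$ almost everywhere. Therefore $\dv\sigma=\lL_0z$ on the whole torus.
\end{proof}

\section{Functional inequalities}\label{app:ineq}

The $L^1$ Poincar\'e inequality on dyadic squares gives
\begin{equation}\label{eq:bv}
\|f-\pi_jf\|_1\lesssim2^{-j}\|f\|_{BV}\;.
\end{equation}
Applying the planar embedding $BV\subset L^2$ to successive powers of a lattice function gives
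\begin{equation}\label{eq:sobolev}
\|f\|_s\lesssim_s\|f\|_{H^1_\eps}\qquad(s<\infty)\;.
\end{equation}

\begin{prop}\label{pr:duality}
For $\kappa\in(0,1)$, we have $|\scal{g,f}|\lesssim\|g\|_{\cC^{-\kappa}}\|f\|_1^{1-\kappa}\|f\|_{BV}^\kappa$.
\end{prop}

\begin{proof}
For bounded $g$, we have $\scal{g,f}=\sum_{j\ge0}\scal{\pi_jg,(\pi_j-\pi_{j-1})f}$. By \eqref{eq:bv}, the $j$-th term is at most a multiple of $2^{\kappa j}\|g\|_{\cC^{-\kappa}}\min(\|f\|_1,2^{-j}\|f\|_{BV})$. Sum over $j$, and extend to $\cC^{-\kappa}$ by density.
\end{proof}

\begin{prop}\label{pr:compact}
Let $I$ be a compact interval, and let $z_\eps$ be lattice functions that are bounded in $L^2(I;H^1_\eps)$ and in $L^\infty(I;L^p)$ for all finite $p$. Assume that $t\mapsto\scal{z_\eps(t),f}$ is equicontinuous for every smooth $f$. Then $\{z_\eps\}$ is relatively compact in $\cC(I;\cC^{-\kappa})$ and in $L^p(I\times\T^2)$, for all $\kappa\in(0,1)$ and finite $p$.
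\end{prop}

\begin{proof}
Equicontinuity extends to all $f\in L^2$ by density. By Arzel\`a--Ascoli, $\{\pi_jz_\eps\}$ is relatively compact in $\cC(I;L^\infty)$ for each $j$. For $p>2/\kappa$ we have $\|z-\pi_jz\|_{\cC^{-\kappa}}\lesssim2^{-j(\kappa-2/p)}\|z\|_p$, which gives the first claim. By \eqref{eq:bv}, $z_\eps-\pi_jz_\eps$ is $O(2^{-j})$ in $L^1(I\times\T^2)$. Interpolation with the higher $L^p$ bounds gives the second.
\end{proof}

\begin{prop}
Let $F$ be a polynomial function of the lattice field, and let $DF$ be its gradient with respect to $\scal{\cdot,\cdot}$. For $p\ge2$,
\begin{equation}\label{eq:poincare}
\|F-\nu_\eps(F)\|_{L^p(\nu_\eps)}\lesssim_p\big\|\,\|DF\|_{H^{-1}_\eps}\big\|_{L^p(\nu_\eps)}\;.
\end{equation}
Moreover, for every probability measure $\rho$ there is a coupling $(\psi,\phi)$ of $\nu_\eps$ and $\rho$ with
\begin{equation}\label{eq:talagrand}
\E\|\phi-\psi\|_{H^1_\eps}^2\lesssim\Ent(\rho|\nu_\eps)\;.
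\end{equation}
\end{prop}

\begin{proof}
The Hessian of the energy in \eqref{eq:nu}, in the direction $f$, is at least $(c_-\wedge1)\|f\|_{H^1_\eps}^2$. So \eqref{eq:talagrand} is Talagrand's inequality for uniformly log-concave measures \cite{OV}, and the case $p=2$ of \eqref{eq:poincare} is the Brascamp--Lieb inequality \cite{BL}.

For $p>2$ and centred $F$, apply the latter to $|F|^{p/2}$:
\[
\|F\|_{L^p}^p\le\|F\|_{L^{p/2}}^p+C_p\|F\|_{L^p}^{p-2}\big\|\,\|DF\|_{H^{-1}_\eps}\big\|_{L^p}^2\;.
\]
If $p\le4$, the first term on the right is controlled by the case $p=2$. Young's inequality and induction over the ranges $p\in(2^j,2^{j+1}]$ complete the proof.
\end{proof}

\end{document}
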